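\documentclass[10pt]{amsart}

\usepackage{amssymb}
\usepackage[top=3.5cm, bottom=2.5cm, outer=2.5cm, inner=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\numberwithin{equation}{section}
\newcommand{\p}{\mathbf{P}}
\newcommand{\e}{\boldsymbol{E}}
\newcommand{\Har}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Stopping times and random walks with the same Poisson boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any two random walks on a countable group which have the same Poisson boundary are joined by a chain of four boundary preserving transformations, each given by a randomized Markov stopping time, and that three do not suffice in general. For walks of finite entropy on hyperbolic and, more generally, acylindrically hyperbolic groups we prove more: two walks have the same Poisson boundary if and only if they become the same walk after stopping times with finite expectation. No moment condition is needed. This is a converse to Forghani's analogue of Abramov's formula.
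\end{abstract}

\maketitle

\section*{Introduction}
In 1943 Kakutani proposed to regard two dynamical systems as equivalent if they become isomorphic after a change of time \cite{Kak43}, and Abramov later found how such a change rescales the entropy \cite{Ab59}. In the theory of random walks on groups, time changes entered through Furstenberg's work on lattices \cite{Fu71}, as a way of modifying the step distribution while keeping the Poisson boundary.

\medskip

The classical modifications of a measure $\mu$ with this property are
\begin{enumerate}
\item[\upshape(i)] convex combinations of the convolution powers of $\mu$ \cite{K83},
\item[\upshape(ii)] the measure induced on a recurrent subgroup \cite{Fu71, HLT14},
\item[\upshape(iii)] Willis's measure $\sum_{i\geq0}\alpha^{*i}*\beta$, where $\mu=\alpha+\beta$ \cite{W90}.
\end{enumerate}
Forghani and Kaimanovich observed that each of them is the distribution $\mu_\tau$ of the walk at a randomized Markov stopping time $\tau$, see \cite{F15, F17}. We call $\mu_\tau$ a \emph{transform} of $\mu$ and write $\mu\to\mu_\tau$. Forghani \cite{F17} showed that a stopping time with finite expectation multiplies the asymptotic entropy and the rate of escape by $\e(\tau)$. The motivating problem of that paper is to find \emph{all} measures which have the same Poisson boundary as $\mu$. As noted there, no general method was available, while all the known examples came from stopping times.

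Two limitations of stopping times have been found since:
\begin{enumerate}
\item[(j)] if $\e(\tau)=\infty$, then the boundary may become strictly larger (Chawla and Frisch \cite{CF25}),
\item[(jj)] the transforms of a transient walk are characterized by an inequality for its Green function (Rost \cite{Ro71}, Zhang \cite{Z26}), which fails already for $(1-\varepsilon)\delta_e+\varepsilon\mu$ with small $\varepsilon$.
\end{enumerate}
By (j) one has to single out the transformations which preserve the boundary, and by (jj) one has to use them in both directions. Analytic criteria for comparing the bounded harmonic functions of two walks are given in \cite{HHS26}. To our knowledge it has remained open, even for free groups, whether stopping times account for all coincidences of Poisson boundaries.

\medskip

We show that they do. If $\mu$ and $\mu'$ are measures on any countable group which have the same Poisson boundary, then there is a chain
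\begin{equation}\label{chain}
\mu\to\eta\leftarrow\lambda\to\eta'\leftarrow\mu'
\end{equation}
of measures all having this boundary (Theorem~\ref{general}). On a product of two free groups, the chain can be neither shortened nor kept within the scope of Abramov's formula (Example~\ref{product}).

\medskip

In negative curvature both defects disappear. On an acylindrically hyperbolic group, two non-degenerate measures of finite entropy have the same Poisson boundary if and only if
\begin{equation}\label{common}
\mu_\tau=\mu'_{\tau'}\qquad\text{for some }\tau,\tau'\text{ with }\e(\tau)<\infty,\ \e(\tau')<\infty
\end{equation}
(Theorem~\ref{main}). In other words, the harmonic measure is a complete invariant for the random walk counterpart of Kakutani equivalence. This is our main result.

Its proof has three steps. First, a non-linear convolution equation produces stopping times $\tau,\tau'$, possibly infinite, with the same terminal distribution, and such that before stopping the two walks move in \emph{disjoint} subsets of the group (Lemma~\ref{phases}). Next, we couple the walks so that they converge to the same boundary point. Since they follow one geodesic ray while avoiding each other, they must keep overtaking each other by long jumps. Finally, we show that these rare jumps, together with a small amount of additional information, determine essentially the whole of the longer path. A comparison of entropies then bounds $\e(\tau)+\e(\tau')$.

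We borrow two ideas from the work on identification of Poisson boundaries. One is that distances along a sample path carry sublinear entropy (Forghani and Tiozzo \cite{FT19}; Chawla, Forghani, Frisch and Tiozzo \cite{CFFT25}). The other is that a WPD element leaves only boundedly many candidates for a position along a geodesic (Maher and Tiozzo \cite{MT18, MT21}). We prove the versions that we need.

\medskip

Combined with the formulas of \cite{F17}, equality (\ref{common}) shows that the harmonic measure determines the asymptotic entropies in all quotient groups and the rates of escape for all gauges, up to one common factor (Corollary~\ref{rates}).

\section{Preliminaries}
This section fixes the notation and collects the properties of stopping times used below.

\subsection{Random walks on groups}
Let $G$ be a countable group with identity $e$, and let $\mu$ be a probability measure on $G$. The random walk $(G,\mu)$ is the sequence $x_0=e$, $x_n=h_1\cdots h_n$, where the increments $h_n$ are independent with distribution $\mu$. The measure $\mu$ is \emph{non-degenerate} if its support generates $G$ as a semigroup. We write $\|\cdot\|$ for the norm of $\ell^1(G)$, $H$ for the entropy of a measure or of a discrete random variable, and $h(\mu)=\lim_n H(\mu^{*n})/n$ for the asymptotic entropy.

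If a random variable $Z$ has countably many values and $q$ is a sub-probability measure on these values, then
\begin{equation}\label{gibbs}
H(Z)\leq\e(-\log q(Z)).
\end{equation}
For $H(\mu)<\infty$ and $0<p\leq1$ put
$$
\omega_\mu(p)=\inf_{s\geq0}\Big\{ps+\e\big(-\log\mu(h_1)-s\big)_+\Big\}.
$$
Then $\omega_\mu(p)\to0$ as $p\to0$, and
\begin{equation}\label{ui}
\e\big(-\mathbf 1_B\log\mu(h_1)\big)\leq\omega_\mu(p)\quad\text{whenever }\p(B)\leq p.
\end{equation}
Since $\mu^{*N}(x_N)\geq\mu(h_1)\cdots\mu(h_N)$, we also have $\omega_{\mu^{*N}}\leq N\omega_\mu$.

\subsection{Poisson boundary}
Denote by $\Har(\mu)$ the space of bounded functions $f$ on $G$ such that $f(x)=\sum_g f(xg)\mu(g)$ for all $x$. For non-degenerate $\mu$, the Poisson formula identifies $\Har(\mu)$ with the space $L^\infty$ of the Poisson boundary, in such a way that evaluation at $e$ becomes integration against the harmonic measure \cite{KV83}. We say that $\mu$ and $\mu'$ \emph{have the same Poisson boundary} if $\Har(\mu)=\Har(\mu')$. For non-degenerate measures this is the definition used in \cite{F17}: there is an equivariant isomorphism of the boundaries which takes one harmonic measure to the other.

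\subsection{Transformed random walks}
A \emph{randomized Markov stopping time} is a random variable $\tau\geq1$ such that each event $\{\tau\leq n\}$ is determined by $h_1,\dots,h_n$ and by auxiliary random variables independent of the increments. Unless stated otherwise, $\tau$ is almost surely finite. The transform $\mu_\tau$ is the distribution of $x_\tau$. We use the following elementary properties.
\begin{enumerate}
\item[(T1)] If $\mu\to\eta$, then $\Har(\mu)\subset\Har(\eta)$, by the optional stopping theorem.
\item[(T2)] Restarting $\tau$ with fresh auxiliary variables gives times $\tau_1<\tau_2<\cdots$ such that $(x_{\tau_n})$ is a sample path of $(G,\mu_\tau)$. Hence the relation $\to$ is transitive, and by Wald's identity the expectations of successive stopping times multiply.
\item[(T3)] The measures $\mu^{*n}$, $n\geq1$, are transforms of $\mu$, and so is any countable convex combination of transforms of $\mu$.
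\end{enumerate}

The following is Forghani's analogue of Abramov's formula. A proof of the first part which is independent of the claim refuted in \cite{CF25} is given in \cite[Theorem D]{Z26}.

\begin{thm}\cite{F17}\label{abramov}
Let $\e(\tau)<\infty$. If $\mu$ and $\mu_\tau$ are non-degenerate and $H(\mu)<\infty$, then $H(\mu_\tau)<\infty$ and $h(\mu_\tau)=\e(\tau)h(\mu)$. If $\mu$ has a finite first moment with respect to a sub-additive gauge, then so does $\mu_\tau$, and the rates of escape satisfy $\ell(\mu_\tau)=\e(\tau)\ell(\mu)$.
\end{thm}

If $\pi$ is a homomorphism of $G$ onto another group, then $\pi\mu_\tau$ is a transform of $\pi\mu$ with the same expectation, because the increments can be lifted to $G$ by means of auxiliary variables. Thus Theorem~\ref{abramov} also applies in all quotients of $G$.

\section{Measures with the same Poisson boundary}
In this section the group is arbitrary, and the measures may have infinite entropy.

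\begin{thm}\label{general}
Let $\mu$ and $\mu'$ be probability measures on a countable group which have the same Poisson boundary. Then there are probability measures $\eta,\lambda,\eta'$ with that Poisson boundary such that
$$
\mu\to\eta\leftarrow\lambda\to\eta'\leftarrow\mu'.
$$
If $\mu$ and $\mu'$ are non-degenerate, then $\eta,\lambda,\eta'$ can be chosen with full support.
\end{thm}

\subsection{Absorbing sequences}
Put $\Har=\Har(\mu)=\Har(\mu')$. Let $J\subset\ell^1(G)$ be the annihilator of $\Har$, as in \cite{W90}, and let $\Sigma$ be the set of probability measures $\theta$ with $\Har\subset\Har(\theta)$. The set $\Sigma$ is closed under convolutions, countable convex combinations and transforms. Moreover, $\sigma*\theta-\sigma\in J$ for all $\sigma\in\ell^1(G)$ and $\theta\in\Sigma$.

\begin{df}
A sequence $(\theta_n)$ in $\Sigma$ is \emph{absorbing} if $\|\sigma*\theta_n\|\to0$ for every $\sigma\in J$.
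\end{df}

\begin{ex}\label{cesaro}
The averages $\theta_n=\frac1n\sum_{k=1}^n\mu^{*k}$ form an absorbing sequence, and so do those of $\mu'$. Indeed, by the Hahn--Banach theorem the elements $\rho-\rho*\mu$ with $\rho\in\ell^1(G)$ are dense in $J$, and $\|(\rho-\rho*\mu)*\theta_n\|\leq2\|\rho\|/n$.
\end{ex}

The first lemma adapts the construction of Liouville measures on amenable groups due to Kaimanovich and Vershik \cite{KV83} and Rosenblatt \cite{Ros81}.

\begin{lem}\label{mixture}
Let $(\theta_n)$ and $(\theta'_n)$ be absorbing sequences. One can choose $n_k\geq k$ with the following property. Put $\kappa_k=\theta_{n_k}$ for odd $k$ and $\kappa_k=\theta'_{n_k}$ for even $k$. Then there is a convex combination $\lambda=\sum_k p_k\kappa_k$ with all $p_k>0$ such that $\Har(\lambda)=\Har$, and $\lambda$ has transforms $\zeta_k\geq p_k\kappa_k$ with $\|\zeta_k-\kappa_k\|\to0$.
\end{lem}
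\begin{proof}
Let $r_k=1/k!$ and $p_k=r_k-r_{k+1}$. Once $\kappa_1,\dots,\kappa_{k-1}$ are chosen, the measure
$$
\rho_k=r_k\sum_{m\geq0}\Big(\sum_{j<k}p_j\kappa_j\Big)^{*m}
$$
belongs to $\Sigma$. Hence $\rho_k-\delta_e\in J$, and we can choose $n_k\geq k$ with $\|\rho_k*\kappa_k-\kappa_k\|\leq1/k$.

Using auxiliary variables, give each increment $g$ of the walk $(G,\lambda)$ the label $j$ with probability $p_j\kappa_j(g)/\lambda(g)$. Stop after the first increment whose label is at least $k$. The resulting transform is
$$
\zeta_k=\rho_k*\Big(\frac1{r_k}\sum_{j\geq k}p_j\kappa_j\Big).
$$
It satisfies $\zeta_k\geq p_k\kappa_k$ and $\|\zeta_k-\kappa_k\|\leq1/k+2r_{k+1}/r_k\to0$. In particular, $(\zeta_k)$ is absorbing.

Clearly $\Har\subset\Har(\lambda)$. Conversely, let $f\in\Har(\lambda)$ and $\sigma\in J$. By (T1), $\langle\sigma,f\rangle=\langle\sigma*\zeta_k,f\rangle\to0$. Taking $\sigma=\delta_x-\delta_x*\mu$ shows that $f\in\Har$.
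\end{proof}

The second lemma turns an approximate coincidence of transforms into an exact one.

\begin{lem}\label{exact}
Let $\mu_1,\mu_2\in\Sigma$. Suppose that $\mu_1\to\kappa_k$ and $\mu_2\to\zeta_k$ for all $k$, that $(\kappa_k)$ is absorbing, and that $\|\kappa_k-\zeta_k\|\to0$. Then $\mu_1$ and $\mu_2$ have common transforms $\eta_k\geq\min(\kappa_k,\zeta_k)$, and the sequence $(\eta_k)$ is absorbing.
\end{lem}
\begin{proof}
Fix $k$ and put $\alpha_0=\kappa_k$, $\beta_0=\zeta_k$. Given finite measures $\alpha_j,\beta_j$ with $\alpha_j-\beta_j\in J$, let $\gamma_j=\min(\alpha_j,\beta_j)$ and
$$
\alpha_{j+1}=(\alpha_j-\gamma_j)*\kappa_{m_j},\qquad\beta_{j+1}=(\beta_j-\gamma_j)*\zeta_{m_j}.
$$
Their difference belongs to $J$, and
$$
\|\alpha_{j+1}-\beta_{j+1}\|\leq\|(\alpha_j-\beta_j)*\kappa_{m_j}\|+\|\beta_j\|\,\|\kappa_{m_j}-\zeta_{m_j}\|\leq2^{-j}
$$
if $m_j$ is chosen large enough. Therefore the masses of $\alpha_j-\gamma_j$ and $\beta_j-\gamma_j$ tend to $0$.

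Run the walk $(G,\mu_1)$ in rounds, numbered from $0$. Round $0$ uses the stopping time which gives $\kappa_k$. If round $j$ ends at $x$, stop for good with probability $\gamma_j(x)/\alpha_j(x)$; otherwise start round $j+1$, which uses the stopping time giving $\kappa_{m_j}$. The position at the end of round $j$ has distribution $\alpha_j$. Thus the procedure terminates almost surely, and it produces the transform $\eta_k=\sum_j\gamma_j$. The same procedure with $\beta_j$ and $\zeta_{m_j}$ shows that $\mu_2\to\eta_k$.

Finally, $\eta_k\geq\gamma_0$ implies $\|\eta_k-\kappa_k\|\leq\|\kappa_k-\zeta_k\|$, so that $(\eta_k)$ is absorbing.
\end{proof}

\subsection{Proof of Theorem~\ref{general}}
Apply Lemma~\ref{mixture} to the two sequences of Example~\ref{cesaro}. We obtain $\lambda$ with $\Har(\lambda)=\Har$. For odd $k$ the measure $\kappa_k$ is a transform of $\mu$, so Lemma~\ref{exact} gives an absorbing sequence $(\eta_k)$ of common transforms of $\mu$ and $\lambda$. By Lemma~\ref{mixture}, applied now to two copies of this sequence, some convex combination $\eta$ of its terms satisfies $\Har(\eta)=\Har$. By (T3), $\mu\to\eta\leftarrow\lambda$. The even values of $k$ give $\eta'$ in the same way.

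If $\mu$ and $\mu'$ are non-degenerate, then every element of $G$ belongs to $\supp\kappa_k\subset\supp\eta_k$ for all large $k$. Hence the three measures have full support. \qed

\subsection{The length of the chain}
The following example shows that Theorem~\ref{general} is optimal, even for symmetric measures with finite support.

\begin{ex}\label{product}
Let $G=F_2\times F_2$, let $\kappa_0$ be the uniform measure on the free generators of $F_2$ and their inverses, and let $\kappa=(\delta_e+\kappa_0)/2$. Put
$$
\mu=\kappa\otimes\kappa,\qquad\mu'=\kappa\otimes\kappa^{*2}.
$$
Let $Q_1,Q_2$ be the commuting Markov operators given by $\kappa_0$ in the two coordinates. The $n$-th power of the Markov operator of $\mu$, or of $\mu'$, is an average of the operators $Q_1^iQ_2^j$ with binomial weights. Multiplication by $Q_1$ or $Q_2$ changes it by $o(1)$ in norm. Therefore both $\Har(\mu)$ and $\Har(\mu')$ consist of the bounded functions fixed by $Q_1$ and $Q_2$.

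Say that a measure has \emph{slope} $s$ if, almost surely, the lengths of both coordinates of $x_n$ tend to infinity and the ratio of the second to the first tends to $s$. Then $\mu$ has slope $1$ and $\mu'$ has slope $2$. By (T2), the slope is inherited by transforms.

We claim that if $\theta_\tau=\mu$, then $\theta$ also has slope $1$. Indeed, $\theta$ is non-degenerate, so its Green function is square summable, by the non-amenability of $G$. Hence, outside a finite set, the probability that the walk $(G,\theta)$ ever reaches $\supp\mu$ is less than one. Since $x_\tau\in\supp\mu$ almost surely, the walk stays in this finite set until time $\tau$. Thus it remains within a bounded distance of the sampled path $(x_{\tau_n})$, which proves the claim. The same argument applies to $\mu'$.

In a chain of three arrows with any directions, the neighbour of $\mu$ would have slope $1$, the neighbour of $\mu'$ would have slope $2$, and one of them would be a transform of the other. So there is no such chain, and no shorter one.

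Furthermore, the ratio of the asymptotic entropies of the two coordinates is $1$ for $\mu$ and $2$ for $\mu'$. By Theorem~\ref{abramov}, no chain of non-degenerate measures of finite entropy, with all expectations finite, joins $\mu$ to $\mu'$.
\end{ex}

\section{Stopping times with finite expectation}
The obstruction in Example~\ref{product} comes from the presence of flats. We now show that there is no obstruction in negative curvature.

\subsection{Groups acting on hyperbolic spaces}
Let $G$ act by isometries on a separable geodesic Gromov hyperbolic space $(X,d)$ with boundary $\partial X$, and fix $o\in X$. In metric expressions we write $x$ for $xo$, and we put $|x|=d(o,xo)$. Throughout this section we assume that the action has two loxodromic elements with disjoint pairs of fixed points, and a loxodromic element $g$ with the \emph{WPD property} \cite{BF02}: for every $b>0$ and all sufficiently large $m$, the set
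\begin{equation}\label{wpd}
\{a\in G:\ d(o,ao)\leq b,\ d(g^mo,ag^mo)\leq b\}
\end{equation}
is finite. The groups with such an action are the acylindrically hyperbolic groups \cite{Os16}. They include the non-elementary hyperbolic groups, the non-elementary discrete groups of isometries of $\mathbb H^n$, the mapping class groups of closed surfaces of genus at least $2$, and $\mathrm{Out}(F_n)$ for $n\geq2$. They are all non-amenable.

Let $(a|b)_x$ be the Gromov product, extended to $\partial X$ in the usual way, and write $(a|b)=(a|b)_o$. There is $\delta>0$ such that, for all $a,b,c\in X\cup\partial X$ and $x,y\in X$,
\begin{enumerate}
\item[(G1)] $(a|c)_x\geq\min\{(a|b)_x,(b|c)_x\}-\delta$,
\item[(G2)] $|(a|b)_x-(a|b)_y|\leq d(x,y)$,
\item[(G3)] $(x|a)_y+(y|a)_x$ differs from $d(x,y)$ by at most $\delta$, and equals $d(x,y)$ if $a\in X$,
\item[(G4)] if $a,b\in X$, then $x$ is within $(a|b)_x+\delta$ of every geodesic from $a$ to $b$.
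\end{enumerate}

\begin{thm}\cite[Theorem 1.1]{MT18}\label{converge}
If $\mu$ is non-degenerate, then $x_no$ converges almost surely to a point $\xi\in\partial X$. The distribution $\nu$ of $\xi$ is non-atomic, and it is the unique $\mu$-stationary probability measure on $\partial X$.
\end{thm}

We call $\nu$ the \emph{hitting measure}. Note that $x_n^{-1}\xi$ has distribution $\nu$ and is independent of $h_1,\dots,h_n$. Also,
\begin{equation}\label{shadow}
\sup_{z\in X}\nu\{\zeta:(z|\zeta)>R\}\to0\quad\text{as }R\to\infty.
\end{equation}
Indeed, by (G1) the square of the left side is at most $\nu\otimes\nu\{(\zeta|\zeta')>R-\delta\}$, and $\nu$ has no atoms.

\subsection{Main result}
The space $\partial X$ gives a concrete model of the Poisson boundary.

\begin{thm}\cite{CFFT25}\label{model}
If $\mu$ is non-degenerate and $H(\mu)<\infty$, then $(\partial X,\nu)$ is the Poisson boundary of $(G,\mu)$.
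\end{thm}

Our main theorem describes the measures which lead to a given $\nu$.

\begin{thm}\label{main}
Let $\mu$ and $\mu'$ be non-degenerate probability measures on $G$ with finite entropy. The following conditions are equivalent:
\begin{enumerate}
\item[\upshape(a)] $\mu$ and $\mu'$ have the same Poisson boundary;
\item[\upshape(b)] $\mu$ and $\mu'$ have the same hitting measure on $\partial X$;
\item[\upshape(c)] $\mu$ and $\mu'$ have a common transform;
\item[\upshape(d)] there are randomized Markov stopping times $\tau,\tau'$ with finite expectations such that $\mu_\tau=\mu'_{\tau'}$, and this measure has full support.
\end{enumerate}
\end{thm}

If (a) holds, then the functions $x\mapsto x\nu(B)$, $B\subset\partial X$, belong to $\Har(\mu')$. So $\nu$ is $\mu'$-stationary, and (b) follows from Theorem~\ref{converge}. Theorem~\ref{model} gives the converse. Obviously (d) implies (c), and (c) implies (b) by (T2). The content of the theorem is the implication from (b) to (d), whose proof does not use Theorem~\ref{model}.

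\subsection{Construction of the stopping times}
The next lemma holds on any countable group. It is a two-sided version of the filling scheme of \cite{Ro71}; the verification of the terminal distribution follows \cite[Theorem 3.1]{Z26}. From now on $(x_n)$ and $(y_n)$ denote sample paths of $(G,\mu)$ and $(G,\mu')$.

\begin{lem}\label{phases}
Let $\mu$ and $\mu'$ be transient measures with full support. There are a partition $G=A\sqcup A'$, randomized Markov stopping times $\tau,\tau'$ with values in $\{1,2,\dots,\infty\}$, and a sub-probability measure $\eta$ with full support such that
$$
\p(\tau<\infty,\ x_\tau=z)=\p(\tau'<\infty,\ y_{\tau'}=z)=\eta(z)\quad\text{for all }z\in G,
$$
and $x_n\in A$ for $1\leq n<\tau$, whereas $y_n\in A'$ for $1\leq n<\tau'$.
\end{lem}
\begin{proof}
Let $U=\sum_{n\geq1}\mu^{*n}$ and $U'=\sum_{n\geq1}(\mu')^{*n}$. For a function $w$ on $G$ with $-U'\leq w\leq U$, write $w=w_+-w_-$ and put
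$$
\Phi(w)=(\mu+w_+*\mu)-(\mu'+w_-*\mu').
$$
The map $\Phi$ preserves the order, and it takes the complete lattice $\{-U'\leq w\leq U\}$ into itself. By the Knaster--Tarski theorem it has a fixed point $w$. Put $m=\mu+w_+*\mu$ and $m'=\mu'+w_-*\mu'$. Then $w=m-m'$, so that
$$
\eta:=\min(m,m')=m-w_+=m'-w_->0.
$$

At each arrival of $(x_n)$ at a point $z$ at a time $n\geq1$, stop with probability $\eta(z)/m(z)$. This defines $\tau$. For a measure $\sigma$, let $T\sigma=(\sigma w_+/m)*\mu$. The expected number of arrivals at $z$ at the times $1\leq n\leq\tau$ is $\sum_{k\geq0}T^k\mu(z)$. On the other hand, $m=\mu+Tm$, whence
$$
m=\sum_{k<n}T^k\mu+T^nm,\qquad0\leq T^nm\leq U*\mu^{*n}.
$$
The last term tends to $0$ pointwise, by transience. Thus the expected number of arrivals at $z$ is $m(z)$, and the probability of stopping at $z$ is $\eta(z)$.

Define $\tau'$ in the same way, using $m'$. The first walk can continue only from the points where $w>0$, and the second only from those where $w<0$. Hence we may take $A=\{w>0\}$.
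\end{proof}

\subsection{Positions along a geodesic}
Three geometric lemmas are needed to bound the expectations of these stopping times. The first one compares two points which are close to the same ray.

\begin{lem}\label{order}
Let $x,y\in X$ and $\xi\in\partial X$ satisfy $(o|\xi)_x\leq R$, $(o|\xi)_y\leq R$ and $d(o,x)\leq d(o,y)$. Then
$$
d(x,y)\leq d(o,y)-d(o,x)+2R+4\delta\qquad\text{and}\qquad(x|\xi)_y\leq2R+3\delta.
$$
\end{lem}
\begin{proof}
By (G3), both $(x|\xi)$ and $(y|\xi)$ are at least $d(o,x)-R-\delta$. Hence $(x|y)\geq d(o,x)-R-2\delta$ by (G1), which is the first inequality. It also follows that $(o|y)_x\leq R+2\delta$, so that $(o|x)_y\geq d(x,y)-R-2\delta$. If $d(x,y)>2R+3\delta$, then $(o|x)_y>R+\delta$, and (G1) together with $(o|\xi)_y\leq R$ gives $(x|\xi)_y\leq R+\delta$. Otherwise $(x|\xi)_y\leq d(x,y)\leq2R+3\delta$ by (G2).
\end{proof}

The second lemma says that the distance travelled by the walk is cheap to describe.

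\begin{lem}\label{radial}
If $\mu$ is non-degenerate and $H(\mu)<\infty$, then $H(\lfloor|x_n|\rfloor)=o(n)$.
\end{lem}
\begin{proof}
Fix $0<\varepsilon<1/8$. Choose $R$ such that the supremum in (\ref{shadow}) is at most $\varepsilon$, and $M$ such that $\mu\{|g|>M\}\leq\varepsilon$. Call a time $k$ \emph{good} if $(o|\xi)_{x_k}\leq R$. Time $0$ is good. Since $(o|\xi)_{x_k}=(x_k^{-1}|x_k^{-1}\xi)$, every time is good with probability at least $1-\varepsilon$.

Mark the step $k\leq n$ if $|h_k|>M$ or if one of the times $k-1$, $k$, $n$ is not good. This happens with probability at most $p=4\varepsilon$. If $n$ is not good, then all steps are marked. Otherwise every maximal run of marked steps $i+1,\dots,j$ begins and ends at good times, and by Lemma~\ref{order},
$$
|x_j|-|x_i|=\pm|h_{i+1}\cdots h_j|
$$
up to an error of $2R+4\delta$. An unmarked step changes the norm by at most $M$.

Let $s_k$ be a blank symbol if the step $k$ is unmarked. Otherwise let $s_k$ be the pair formed by $h_k$ and the sign of its run, chosen arbitrarily if $n$ is not good. In both cases $s_1,\dots,s_n$ determine $|x_n|$ up to an error $Cn$, where $C$ does not depend on $n$. Apply (\ref{gibbs}) with the weight $1-p$ for the blank and $p\mu(g)/2$ for $(g,\pm)$. By (\ref{ui}),
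$$
H(s_k)\leq-\log(1-p)+p\log(2/p)+\omega_\mu(p).
$$
Since $H(\lfloor|x_n|\rfloor)\leq\sum_kH(s_k)+\log(2Cn+2)$, the claim follows by letting $\varepsilon\to0$.
\end{proof}

The third lemma says that a typical position is determined, up to boundedly many choices, by a point behind it, the distance from that point, and any point far ahead. It is immediate for a hyperbolic group acting on its Cayley graph, and it is the only place in the proof of (d) where the WPD property is used.

\begin{lem}\label{candidates}
Let $\nu$ be the hitting measure of a measure $\mu$ with full support, and let $R,\varepsilon>0$. There are a Borel set $\K\subset\partial X$ with $\nu(\K)\geq1-\varepsilon$, a number $D$ and an integer $L$ such that, for all $q,p\in G$ and all integers $r\geq0$, the set
$$
E(q,p,r)=\big\{x\in G:\ \lfloor d(q,x)\rfloor=r,\text{ and }(q|\xi)_x\leq R,\ (p|\xi)_x\geq D\text{ for some }\xi\in x\K\big\}
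$$
has at most $L$ elements.
\end{lem}
\begin{proof}
Let $g$ be the WPD element. Choose $c$ such that $(g^m|g^{-m})\leq c-\delta$ for all $m$, and such that the supremum in (\ref{shadow}) is at most $1/2$ for the threshold $c$. Put $c_0=c+\delta$ and $b=2(c_0+3\delta+1)$. Fix $m$ such that $|g^m|>2c+2\delta$ and the set (\ref{wpd}) is finite, with $N_0$ elements. The corresponding set for $g^{-m}$ is conjugate to it.

For $u\in G$ and $w\in\{g^m,g^{-m}\}$, say that $\xi$ \emph{crosses} $(u,w)$ if
$$
|uw|\geq|u|,\qquad(o|\xi)_u\leq c_0,\qquad(o|\xi)_{uw}\leq c_0.
$$
This is the case if $(o|uw)_u\leq c$ and $(u|\xi)_{uw}\leq c$. Indeed, then $|uw|\geq|u|+|w|-2c$, and by (G3) both $(uw|\xi)_u$ and $(o|u)_{uw}$ exceed $c+\delta$, so that (G1) gives the other two inequalities.

By (G1), for each value of $x_n$ one of the two elements $w$ satisfies $(o|x_nw)_{x_n}=(x_n^{-1}|w)\leq c$. Given $h_1,\dots,h_n$, the probability that $h_{n+1}=w$ and $(x_n|\xi)_{x_{n+1}}\leq c$ is at least $\frac12\min\mu(g^{\pm m})$. By L\'evy's zero-one law this happens for infinitely many $n$ almost surely. Since $|x_n|\to\infty$, there is a finite set $V$ of elements $u$ with $|u|>R+c_0+3\delta$ such that
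$$
\K=\{\xi:\ \xi\text{ crosses some }(u,w)\text{ with }u\in V\}
$$
has measure at least $1-\varepsilon$. Put $D_0=\max_{u\in V}|u|+|g^m|$ and $D=D_0+c_0+3\delta$.

Let $x\in E(q,p,r)$, let $\xi$ be as in the definition of this set, and suppose that $x^{-1}\xi$ crosses $(u,w)$ with $u\in V$. Let $v$ be either $xu$ or $xuw$. Then $(x|\xi)_v\leq c_0$ and $R+c_0+3\delta<d(x,v)\leq D_0$. By (G3), $(v|\xi)_x>R+\delta$, so that $(q|v)_x\leq R+\delta$ by (G1). Consequently $(x|q)_v>c_0+2\delta$. By (G2), also $(p|\xi)_v>c_0+2\delta$. Now
$$
c_0\geq(x|\xi)_v\geq\min\{(x|q)_v,(q|p)_v,(p|\xi)_v\}-2\delta
$$
shows that $(q|p)_v\leq c_0+2\delta$.

Fix a unit speed geodesic $\gamma$ from $qo$ to $po$. By (G4), the points $xuo$ and $xuwo$ are within $b/2$ of points $\gamma(t_1)$ and $\gamma(t_2)$, where $t_1,t_2$ are integers with $|t_i-r|\leq D_0+b/2+1$. For given $w,t_1,t_2$, there are at most $N_0$ possibilities for $xu$, since for any two of them, $v_1$ and $v_2$, the element $v_1^{-1}v_2$ moves both $o$ and $wo$ by at most $b$. Therefore $E(q,p,r)$ has at most $2|V|N_0(2D_0+b+3)^2$ elements.
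\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Suppose that $\mu$ and $\mu'$ have the same hitting measure $\nu$. By (T2) we may replace each of them with a transform obtained from a stopping time with finite expectation. Replacing $\mu$ with $\sum_{k\geq1}2^{-k}\mu^{*k}$, and similarly $\mu'$, we may assume that both measures have full support. Their entropies remain finite. Since $G$ is non-amenable, Kesten's theorem \cite{Ke59} shows that the convolution operators of $\mu$ and $\mu'$ on $\ell^2(G)$ have norms at most $e^{-c}$ for some $c>0$. In particular, all atoms of $\mu^{*N}$ and $(\mu')^{*N}$ are at most $e^{-cN}$.

\medskip

\noindent\emph{Step 1: choice of the constants.}
Choose $\varepsilon>0$ such that $\omega_\mu(7\varepsilon)$ and $\omega_{\mu'}(7\varepsilon)$ are at most $c/8$. Choose $R$ such that the supremum in (\ref{shadow}) is at most $\varepsilon$, and put $R_1=2R+3\delta$. Let $\K,D,L$ and the sets $E(q,p,r)$ be given by Lemma~\ref{candidates} for $R_1$ and $\varepsilon$.

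These objects do not change when $\mu$ and $\mu'$ are replaced with their $N$-th convolution powers. We make this replacement with $N$ large, and put $B=cN$. By Lemma~\ref{radial} we can arrange that
\begin{equation}\label{constants}
\max_g\mu(g)\leq e^{-B},\qquad\omega_\mu(7\varepsilon)\leq B/8,\qquad\log(3L)+H(\chi)\leq B/8,
\end{equation}
where $\chi$ is the distribution of $\lfloor|h_1|\rfloor$, and that the same inequalities hold for $\mu'$.

Next choose $M$ such that $\{|g|>M\}$ has mass at most $\varepsilon$ for both measures, and put $D_1=D+M+R_1+\delta$. For $\zeta\in\partial X$ let
$$
S(\zeta)=\{y\in G:\ y^{-1}\zeta\in\K,\ (o|\zeta)_y\leq R_1,\ |y|\leq D_1\}.
$$
For $\nu$-almost every $\zeta$ there is $p\in G$ with $(p|\zeta)\geq D+D_1$. Then $S(\zeta)\subset\bigcup_{r\leq D_1}E(e,p,r)$ by (G2), so $S(\zeta)$ is finite. Choose a non-empty finite set $F\subset G$ with $\nu\{\zeta:S(\zeta)\subset F\}\geq1-\varepsilon$. Finally, choose an integer $K$ such that, with probability at least $1-\varepsilon$, we have $(x_l|\xi)\geq D$ for all $l\geq K$, and such that the same holds for the walk $(G,\mu')$.

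\medskip

\noindent\emph{Step 2: the coupling.}
Let $A,A',\tau,\tau',\eta$ be given by Lemma~\ref{phases}. Put $x_\tau=\infty$ if $\tau=\infty$, and let $\xi$ be the limit of the whole path $(x_n)$, which we continue after time $\tau$. For $z\in G$ and a Borel set $Y\subset\partial X$,
$$
\p(x_\tau=z,\ \xi\in Y)=\eta(z)\,z\nu(Y),\qquad\p(x_\tau=\infty,\ \xi\in Y)=\nu(Y)-\eta*\nu(Y).
$$
The second walk satisfies the same formulas. Taking the two walks conditionally independent given this pair of variables, we obtain a coupling in which both paths converge to the same point $\xi$, and $x_\tau=y_{\tau'}$.

Fix $n$, and put $\sigma=\min(\tau,n)$, $\sigma'=\min(\tau',n)$ and $t=\e(\sigma)+\e(\sigma')$. We shall bound $t$ independently of $n$.

\medskip

\noindent\emph{Step 3: the code.}
Call the step $k\leq\sigma$ of the first walk \emph{free} if all the following conditions hold:
\begin{enumerate}
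\item[(F1)] $k\geq2$ and $x_{k-1}F\subset A$;
\item[(F2)] $|h_k|\leq M$;
\item[(F3)] $(o|\xi)_{x_{k-1}}\leq R$ and $(x_{k-1}|\xi)_{x_k}\leq R$;
\item[(F4)] $x_{k-1}^{-1}\xi\in\K$ and $x_k^{-1}\xi\in\K$;
\item[(F5)] $S(x_{k-1}^{-1}\xi)\subset F$;
\item[(F6)] $(x_l|\xi)_{x_k}\geq D$ for all $l\geq k+K$.
\end{enumerate}
The free steps of the second walk are defined in the same way, with $A'$ in place of $A$.

The \emph{code} of a walk has one symbol for each of its steps up to time $\sigma$, respectively $\sigma'$, followed by an end marker. The symbol of a step which is not free is its increment $h_k$. The symbol of a free step is the pair formed by $r_k=\lfloor|h_k|\rfloor$ and an index in $\{1,\dots,L\}$, which will be specified in Step 4.

Let us estimate the entropy of the code of the first walk. The event $\{k\leq\sigma\}$ and condition (F1) are determined by the past, that is, by $h_1,\dots,h_{k-1}$ and the auxiliary variables. Given the past, $h_k$ has distribution $\mu$, and by Step 1 the probability that one of (F2)--(F6) fails is at most $7\varepsilon$.

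If $2\leq k\leq\tau$ and (F1) fails, then with conditional probability at least $f=\min_F\mu$ we have $x_k\notin A$, which forces $\tau=k$. Hence the expected number of steps $k\leq\tau$ at which (F1) fails is at most $1+1/f$. By (\ref{ui}) and (\ref{constants}),
$$
\e\Big(\sum_{k\leq\sigma\text{ not free}}-\log\mu(h_k)\Big)\leq\frac B8\e(\sigma)+(1+1/f)H(\mu).
$$

Give the weight $\mu(g)/3$ to the symbol $g\in G$, the weight $\chi(r)/(3L)$ to each pair with first entry $r$, and the weight $1/3$ to the end marker. The products of these weights form a probability distribution on codes. By Wald's identity, $\e\sum_{k\leq\sigma}-\log\chi(r_k)=H(\chi)\e(\sigma)$. Therefore (\ref{gibbs}) and (\ref{constants}) bound the entropy of the code by $\frac B4\e(\sigma)$ plus a constant, however the indices are chosen. The same holds for the second walk. Thus the pair $Z$ of the two codes satisfies
\begin{equation}\label{upper}
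H(Z)\leq\frac B4t+C,
\end{equation}
where $C$ does not depend on $n$.

\medskip

\noindent\emph{Step 4: decoding.}
Fix an enumeration of each set $E(q,p,r)$. We describe a procedure which reads $Z$ and recovers initial segments of the two paths. At the same time we specify the indices; those which the procedure never reads are set equal to $1$.

Suppose that $x_0,\dots,x_i$ and $y_0,\dots,y_j$ are known, with $i<\sigma$ and $j<\sigma'$. If the next step of one of the walks is not free, then its increment is in the code, and we advance that walk. Assume that both next steps are free. Then $i,j\geq1$, so that $x_i\in A$ and $y_j\in A'$.

Suppose that $|x_i|\leq|y_j|$; in the opposite case exchange the roles of the walks. By (F3) for both walks and Lemma~\ref{order}, $(x_i|\xi)_{y_j}\leq R_1$. If $d(x_i,y_j)\leq D_1$, then (F4) for the second walk and (F5) for the first would give
$$
x_i^{-1}y_j\in S(x_i^{-1}\xi)\subset F,
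$$
and then $y_j\in A$ by (F1), which is impossible. Hence $d(x_i,y_j)>D_1$. By (G3), $(y_j|\xi)_{x_i}\geq D+M$, and by (G2) and (F2), $(y_j|\xi)_{x_{i+1}}\geq D$. Together with (F3) and (F4) this shows that
$$
x_{i+1}\in E(x_i,y_j,r_{i+1}).
$$
This set is known. We let the index of the step $i+1$ be the number of $x_{i+1}$ in its enumeration, and so $x_{i+1}$ is recovered.

We continue until one of the codes is exhausted, say that of the second walk. If $\sigma'=n$, we stop. If $\sigma'<n$, then $\sigma'=\tau'$, and we know the point $z=y_{\tau'}=x_\tau$. For a free step $k\leq\sigma-K$ of the first walk, condition (F6) with $l=\tau$ gives $(z|\xi)_{x_k}\geq D$, and so $x_k\in E(x_{k-1},z,r_k)$. Defining the remaining indices by means of these sets, we recover the first path at least up to time $\sigma-K$.

Let $W$ be the longer of the two recovered sequences of increments, taken from the first walk in case of a tie, together with the name of the walk to which it belongs. Then $W$ is a function of $Z$, and in all cases its length satisfies
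$$
\operatorname{length}(W)\geq\max(\sigma,\sigma')-K\geq\frac{\sigma+\sigma'}2-K.
$$

\medskip

\noindent\emph{Step 5: conclusion.}
By (\ref{constants}), either walk begins with a prescribed sequence of $k$ increments with probability at most $e^{-Bk}$. Hence each value of $W$ of length $k$ has probability at most $e^{-Bk}$, and
$$
B\Big(\frac t2-K\Big)\leq B\,\e(\operatorname{length}(W))\leq H(W)\leq H(Z)\leq\frac B4t+C
$$
by (\ref{upper}). Thus $t\leq4K+4C/B$ for every $n$. Letting $n\to\infty$, we obtain $\e(\tau)+\e(\tau')<\infty$. In particular, both stopping times are almost surely finite, and $\mu_\tau=\eta=\mu'_{\tau'}$. \qed

\section{Entropy and rate of escape}
We keep the assumptions of Section 3 on the action of $G$. Theorem~\ref{main} allows one to apply Abramov's formula to any two walks of finite entropy with the same harmonic measure.

\begin{cor}\label{rates}
Let $\mu$ and $\mu'$ be non-degenerate measures on $G$ with finite entropy and the same hitting measure, and let $a=h(\mu')/h(\mu)$. Then
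$$
h(\pi\mu')=a\,h(\pi\mu)
$$
for every homomorphism $\pi$ of $G$ onto another group, and
$$
\ell(\mu')=a\,\ell(\mu)
$$
for every sub-additive gauge with respect to which both measures have a finite first moment.
\end{cor}
\begin{proof}
Both asymptotic entropies are positive, since $G$ is non-amenable. Let $\eta=\mu_\tau=\mu'_{\tau'}$ be as in Theorem~\ref{main}(d). By Theorem~\ref{abramov}, $\e(\tau)h(\mu)=h(\eta)=\e(\tau')h(\mu')$, so that $a=\e(\tau)/\e(\tau')$. The same theorem, applied to the images of the three measures under $\pi$ and to their rates of escape, gives the two formulas.
\end{proof}

Example~\ref{product} shows that both Theorem~\ref{main} and Corollary~\ref{rates} fail for $F_2\times F_2$, with the hitting measure on $\partial F_2\times\partial F_2$. The assumption of finite entropy cannot be dropped from Theorem~\ref{main} either: the measure on $F_2$ constructed in \cite{CF25} is a transform of the lazy simple random walk, but it has a larger Poisson boundary.

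\end{document}
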